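# Arithmetic $\mathcal D$-modules on abelian varieties are sheaves on the space of convergent connections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an abelian scheme over a complete discrete valuation ring of mixed characteristic. We prove the Laumon–Rothstein theorem for Berthelot's arithmetic $\mathcal D$-modules: the derived category of coherent $\mathcal D^\dagger$-modules on $X$ is equivalent to that of overconvergent coherent sheaves on the locus of convergent connections of rank one. This locus is the image of the perfectoid cover of the dual abelian variety in its universal vector extension. We deduce generic vanishing for holonomic modules and, over a finite residue field, the linearity of the jump loci of characters of order prime to $p$. No Frobenius structure is required.

## 0. Introduction

### 0.1. Motivation

Let $K$ be a complete discretely valued field of characteristic $0$, with ring of integers $R$, uniformizer $\varpi$ and perfect residue field $k$ of characteristic $p>0$. Let $X$ be an abelian scheme over $R$ of relative dimension $g\ge1$, let $A$ be its dual, and put $\omega=\Gamma(X,\Omega^1_{X/R})$. The algebraically trivial line bundles with connection on $X$ are classified by the universal vector extension
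$$0\longrightarrow \omega\longrightarrow A^\natural\longrightarrow A\longrightarrow 0 .$$
Laumon [Lau96] and Rothstein [Rot96] proved that the derived category of coherent $\mathcal D$-modules on $X_K$ is equivalent to that of coherent sheaves on $A^\natural_K$.

On the special fiber $X_k$, the coefficients for $p$-adic cohomology are modules over Berthelot's ring $\mathcal D^\dagger$ of differential operators of infinite order. The Fourier transform of these modules on affine space is due to Noot-Huyghe [Huy04]; see [Qin26] for a recent approach by Cartier duality. The corresponding problem on abelian varieties was taken up by Viguier [Vig22], who defined a transform for operators of level $0$. To my knowledge no equivalence was known for $\mathcal D^\dagger$, and the space that should replace $A^\natural$ had not been identified.

Let $\Sigma$ be the set of points of the Berkovich space $A_K^{\natural,\mathrm{an}}$ at which the connection is *convergent*, that is, whose Taylor isomorphism converges on the tube of the diagonal. For an affine open $U\subset A_k$, let $\mathcal B^\dagger(U)$ be the ring of germs along $\Sigma$ of analytic functions on the part of $A_K^{\natural,\mathrm{an}}$ lying over the tube of $U$. Coherent $\mathcal B^\dagger$-modules are the same as germs along $\Sigma$ of coherent analytic sheaves (§2.3).

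**Main Theorem** (Theorem 4.1). *The Poincaré bundle defines an equivalence*
$$\mathrm F:\ D^b_{\mathrm{coh}}(\mathcal D^\dagger)\ \xrightarrow{\ \sim\ }\ D^b_{\mathrm{coh}}(\mathcal B^\dagger).$$

There is no restriction on $p$ or on the ramification of $K$, and an integral equivalence holds at each finite level. For a Jacobian, this is the categorical form of unramified geometric class field theory, in degree zero, for arithmetic $\mathcal D$-modules. The behaviour of $\mathrm F$ under Frobenius pull-back is not studied here.

### 0.2. Main results

The set $\Sigma$ has an explicit description. Let $C$ be a complete algebraically closed extension of $K$ and put $\tilde A(C)=\varprojlim_{\times p}A(C)$. This is the group of points of the perfectoid cover of $A$ [B+22]. Let $A^{\mathrm{mult}}$ be the multiplicative part of $A[p^\infty]$.

**Theorem 1** (Theorem 3.1). *The set $\Sigma$ is compact, and there is an exact sequence*
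$$0\longrightarrow \mathrm T_pA^{\mathrm{mult}}\longrightarrow \tilde A(C)\longrightarrow \Sigma(C)\longrightarrow0 .$$

Let $M$ be a coherent $\mathcal D^\dagger$-module. A point $z$ of $\Sigma$ with values in a finite extension of $K$ gives a line bundle with connection $L_z$, and we put
$$H^i(M,z)=\mathbb H^{g+i}(X_k,\ \Omega^\bullet_X\otimes L_z\otimes M).$$
Call $M$ *holonomic* if $\mathcal Ext^i_{\mathcal D^\dagger}(M,\mathcal D^\dagger)=0$ for $i\ne g$ [Car11]. For modules with Frobenius structure this is Berthelot's notion [Vir00].

**Theorem 2.** *There is a perfect complex $P$ on a compact analytic neighbourhood of $\Sigma$ whose derived fiber at each such $z$ has cohomology $H^*(M,z)$. If $M$ is holonomic and the neighbourhood is small enough, then the locus where the derived fiber of $P$ has cohomology in degree $i$ has codimension at least $|i|$.*

Let $T$ be the group of points of $A^\natural(\bar K)$ of finite order prime to $p$. These are the connections with finite monodromy of order prime to $p$. Reduction identifies $T$ with the prime-to-$p$ torsion of $A(\bar k)$. For an abelian subvariety $B\subset A_{\bar k}$ put $T_B=T\cap B(\bar k)$.

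**Theorem 3.** *Suppose $k$ finite. Let $M$ be a coherent $\mathcal D^\dagger$-module, $i\in\mathbb Z$ and $d\geq1$. Then*
$$\{z\in T:\ \dim H^i(M,z)\ge d\}$$
*is a finite union of cosets $t+T_B$. If $M$ is holonomic, each $B$ has codimension at least $|i|/2$.*

Over $\mathbb C$, results of this type are due to Krämer–Weissauer [KW15] and Schnell [Sch15]. In characteristic $p$, generic vanishing fails for canonical sheaves [HK15]. For $\ell$-adic sheaves it was obtained by Weissauer [Wei16] and Esnault–Kerz [EK21], using an arithmetic structure on the sheaf. The modules above need not carry one.

### 0.3. The role of twisted operators

For each $m$, the global differential operators of level $m$ on the Poincaré bundle form a commutative $\mathcal O_A$-algebra $\mathcal B_m$. Its spectrum is a model of $A_K^\natural$. The integral points of these models form a fundamental system of neighbourhoods of $\Sigma$. Mukai's transform exchanges induction to $\mathcal D^{(m)}$ with induction to $\mathcal B_m$. We show that this survives completion and passage to the limit, and that the induced objects generate both categories.

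Several ingredients come from earlier work.

- The exchange of two algebras by Mukai's transform is the mechanism of Polishchuk–Rothstein [PR01]. The generation argument is modelled on Huyghe's for projective space [Huy97].
- The map $\tilde A\to A^\natural$ and its relation to the Hodge–Tate map go back to Mazur–Messing [MM74] and Coleman [Col84]. We use them in the form given by Maculan [Mac20].
- The deduction of generic vanishing from bounds on a complex and on its dual follows [Hac04, Sch15, BSS18].
- Theorem 3 rests on a Manin–Mumford theorem for analytic subsets near $\Sigma$ (Theorem 5.1). For algebraic subvarieties, Manin–Mumford is due to Raynaud [Ray83] and Hindry [Hin88]. Our subsets are neither algebraic nor proper. We linearize them by Frobenius weights, a device used for $\ell$-adic characters in [EK21].

### 0.4. Reminders and conventions

For a smooth morphism of flat $R$-schemes with local coordinates $t_1,\dots,t_g$, the ring $\mathcal D^{(m)}$ of operators of level $m$ has the $\mathcal O$-basis
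$$\lfloor \nu/p^m\rfloor!\ \frac{\partial^\nu}{\nu!},\qquad \nu\in\mathbb N^g .$$
Its formation commutes with base change. Its graded ring for the order filtration is commutative and generated in degrees $\le p^m$ [Ber96, §2.2]. On $X_k$ let $\widehat{\mathcal D}{}^{(m)}$ be the $\varpi$-adic completion of $\mathcal D^{(m)}_{X/R}$, and let $\mathcal D^\dagger=\varinjlim\widehat{\mathcal D}{}^{(m)}[1/p]$. We use the following results of Berthelot.

* **(B1)** These sheaves of rings are coherent. The sections of $\widehat{\mathcal D}{}^{(m)}$ on affine opens are Noetherian, and its coherent modules are $\varpi$-adically complete [Ber96, §§3.2–3.3, 3.6].
* **(B2)** The ring $\mathcal D^\dagger$ is flat over $\widehat{\mathcal D}{}^{(m)}$. Every coherent $\mathcal D^\dagger$-module comes from a coherent $\widehat{\mathcal D}{}^{(m)}$-module for some $m$ [Ber96, §§3.4–3.6].
* **(B3)** Coherent modules over these rings are perfect [Ber00, §4.4].

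Let $\mathcal P$ be the rigidified Poincaré bundle on $X\times A$, and let $p_X,p_A$ be the projections. Mukai's functor
$$\Phi=Rp_{A*}(\mathcal P\otimes p_X^*-):\ D^b_{\mathrm{qc}}(X)\to D^b_{\mathrm{qc}}(A)$$
is an equivalence, with inverse $Rp_{X*}(\mathcal P^{-1}\otimes p_A^*-)[g]$ [Muk87, Theorem 1.1]. Both functors preserve perfect complexes.

The schemes $X$ and $A$ are projective, and we fix an ample line bundle $\mathcal O(1)$ on each. Modules are left modules. Sheaves on a special fiber are also regarded as sheaves on the whole scheme. Derived categories carry their usual dg enhancements.

## 1. Applications to generic vanishing

In this section Theorems 2 and 3 are deduced from the results of §§2–5.

### 1.1. The transform of a holonomic module

For $N\in D^b_{\mathrm{coh}}(\mathcal B^\dagger)$ put $N^\vee=R\mathcal Hom(N,\mathcal B^\dagger)$.

**Proposition 1.1.** *If $M$ is holonomic, then $\mathrm F(M)$ and $\mathrm F(M)^\vee$ lie in $D^{\ge0}$.*

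*Proof.* By Lemma 4.3 and the hypercohomology spectral sequence, a complex $N$ lies in $D^{\geq0}$ as soon as $R\Gamma(N(r))$ does for all large $r$.

For $r\ge1$, the twists of $\mathcal O(r)$ by $\mathrm{Pic}^0$ have cohomology only in degree $0$, and those of $\mathcal O(-r)$ only in degree $g$. Hence $\mathcal O(-r)=\Phi(E^-)$ and $\mathcal O(r)=\Phi(E^+[g])$ for vector bundles $E^\pm$ on $X$. Theorem 4.1 (1) and (2) give
$$R\Gamma(\mathrm F(M)(r))=R\mathrm{Hom}_{\mathcal O_X}(E^-,M),$$
$$R\Gamma(\mathrm F(M)^\vee(r))=R\Gamma\big(R\mathcal Hom_{\mathcal D^\dagger}(M,\mathcal D^\dagger)\otimes E^+\big)[g].$$
The first complex lies in $D^{\ge0}$ because $M$ is a module. The second does because $M$ is holonomic. ∎

### 1.2. Proof of Theorem 2

Write $M=\mathcal D^\dagger\otimes M_m$ as in (B2). The generic fiber of $\mathrm F_m(M_m)$ is a perfect complex $P$ on the neighbourhood $W_m$ of $\Sigma$ defined in §2.2. By Theorem 4.1 (3) and (4), its germ is $\mathrm F(M)$ and its fibers are as stated.

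Suppose $M$ holonomic. By Proposition 1.1 and flatness (§2.3), the cohomology sheaves of $P$ and $P^\vee$ in negative degrees have zero germ. After increasing $m$, they vanish.

Let $Q$ be the algebra of an affinoid domain in $W_m$; it is a regular ring. Let $\mathfrak p\subset Q$ be a prime of height $c$. Represent $P_{\mathfrak p}$ by a minimal complex of free modules, and let $a$ be its lowest degree. If $a<0$, then $P^a\to\cdots\to P^0$ is a minimal resolution of length $-a$, so $a\ge-c$. The same argument for $P^\vee$ shows that the highest degree is at most $c$. Thus $H^i(P\otimes^L\kappa(\mathfrak p))\neq0$ forces $c\ge|i|$. ∎

### 1.3. Proof of Theorem 3

The locus $Z\subset W_m$ where the $i$-th cohomology of the fiber of $P$ has dimension $\ge d$ is defined by minors. It is therefore a closed $K$-analytic subset. If $M$ is holonomic, then $\dim Z\le 2g-|i|$. Since $T\subset\Sigma$ (Remark 3.2), the set in question is $T\cap Z$, and Theorem 5.1 applies. ∎

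**Corollary 1.2.** *Suppose $k$ finite and $M$ holonomic. As $N$ ranges over the integers prime to $p$, the number of $z\in T$ with $Nz=0$ and $H^i(M,z)\ne0$ is $O(N^{2g-|i|})$.*

*Proof.* A coset of $T_B$ contains at most $N^{2\dim B}$ points killed by $N$. ∎

## 2. Models of the universal vector extension

### 2.1. Twisted operators

Put
$$\mathcal E_m=\mathcal P\otimes\mathcal D^{(m)}_{X\times A/A}\otimes\mathcal P^{-1},\qquad \mathcal B_m=p_{A*}\mathcal E_m .$$
These are sheaves of rings, filtered by the order, in which $\mathcal O_A$ is central.

**Proposition 2.1.**

1. *The multiplication maps $\mathcal O_{X\times A}\otimes_{\mathcal O_A}\mathcal B_m\to\mathcal E_m$ and $\mathcal B_m\otimes_{\mathcal O_A}\mathcal O_{X\times A}\to\mathcal E_m$ are bijective.*
2. *There is a finitely generated flat graded $R$-algebra $S_m$ such that $\operatorname{gr}\mathcal D_X^{(m)}=\mathcal O_X\otimes S_m$ and $\operatorname{gr}\mathcal B_m=\mathcal O_A\otimes S_m$.*
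3. *The algebra $\mathcal B_m$ is commutative, $\mathcal B_m[1/p]=\mathcal B_0[1/p]$, and $\operatorname{Spec}\mathcal B_0=A^\natural$.*

*Proof.* Regard $Y=X\times A$ as an abelian scheme over $A$, with addition $\mu$ and zero section $e$. View $Y\times_AY$ as a $Y$-scheme through $\mathrm{pr}_1$. Its automorphism $(\mathrm{pr}_1,\mu)$ pulls $\mathrm{pr}_2^*\mathcal P$ back to $\mu^*\mathcal P\cong\mathrm{pr}_1^*\mathcal P\otimes\mathrm{pr}_2^*\mathcal P$. Twisting by a line bundle from the base does not change the relative operators. Hence $\mu^*\mathcal E_m\cong\mathrm{pr}_2^*\mathcal E_m$ as filtered left $\mathcal O$-modules.

Restricting along $y\mapsto(y,0)$ gives a filtered isomorphism $\mathcal E_m\cong p_A^*e^*\mathcal E_m$. Since $p_{A*}\mathcal O_Y=\mathcal O_A$, the first map in (1) is a filtered isomorphism, and $\operatorname{gr}\mathcal B_m=p_{A*}\operatorname{gr}\mathcal E_m$. The second map in (1) has the same associated graded map as the first, so it is also bijective.

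We have $\operatorname{gr}\mathcal E_m=p_X^*\operatorname{gr}\mathcal D_X^{(m)}$. Restricting to the zero section of $A$ shows that $\operatorname{gr}\mathcal D_X^{(m)}=\mathcal O_X\otimes S_m$, where $S_m$ is its algebra of global sections. This algebra is also its fiber along the zero section of $X$, hence is flat and finitely generated. This proves (2).

The equality $\mathcal B_m[1/p]=\mathcal B_0[1/p]$ is clear. The algebra $\mathcal B_0$ is generated by its part $\mathfrak a$ of order $\le1$, which is an extension
$$0\longrightarrow\mathcal O_A\longrightarrow\mathfrak a\longrightarrow\mathcal O_A\otimes\operatorname{Lie}X\longrightarrow0. \tag{2.1}$$
At a geometric point $y$ of $A_K$, the $\mathbb G_m$-torsor of $\mathcal P_y$ is a commutative algebraic group, and $\mathfrak a_y$ is its Lie algebra. So $\mathcal B_0[1/p]$ is commutative, and so is its subring $\mathcal B_m$.

By (2), $\mathcal B_0$ is the quotient of $\operatorname{Sym}\mathfrak a$ that identifies the section $1$ of $\mathfrak a$ with the unit. Its spectrum classifies splittings of (2.1), that is, connections on $\mathcal P$. This is $A^\natural$ [MM74, Chapter I]. ∎

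Since $A^\natural$ is the universal extension, the boundary map $\operatorname{Lie}X\to H^1(A,\mathcal O_A)$ of (2.1) is an isomorphism.

### 2.2. Integral points

Let $W_m\subset A_K^{\natural,\mathrm{an}}$ be the generic fiber of the $\varpi$-adic completion of $\operatorname{Spec}\mathcal B_m$. It is the compact analytic domain defined, locally over $A_k$, by the inequalities $|b|\le1$ for $b\in\mathcal B_m$. We have $W_{m+1}\subset W_m$.

Let $z=(y,\nabla)\in A^\natural(C)$, with $y\in A(C)=A(\mathcal O_C)$. Near the origin of the special fiber choose coordinates $t$ on $X$ vanishing on the zero section. Choose also a generator $\varepsilon$ of $\mathcal P_y$ there, with $\varepsilon(0)=1$. The formal horizontal section with value $1$ at the origin is
$$s_z=\Big(\sum_\nu c_\nu(z)\,t^\nu\Big)\varepsilon,\qquad c_\nu(z)\in C .$$
It satisfies $s_{z+z'}=s_z\otimes s_{z'}$.

**Proposition 2.2.**

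1. *A point $z$ lies in $W_m$ if and only if $\lfloor\nu/p^m\rfloor!\,c_\nu(z)\in\mathcal O_C$ for all $\nu$. Moreover $W_m$ is a subgroup.*
2. *Given $N$, for all large $n$ one has $c_\nu(p^nz)\in\mathcal O_C$ for all $z\in W_0(C)$ and $|\nu|\le N$. In particular $p^nW_0\subset W_m$ for $n$ large.*
3. *The domain $W_m$ is a neighbourhood of $W_{m+1}$.*

*Proof.* (1) The operators $\nabla_v$, for $v\in \operatorname{Lie}X$, generate the ideal of $z$ in the fiber over $y$, and they kill $s_z$. Thus the value of $b\in\mathcal B_m$ at $z$ is $(bs_z)(0)$. By Proposition 2.1 (1), $\mathcal B_m$ is the fiber of $\mathcal E_m$ along the zero section of $X$. The basis of §0.4 then gives the criterion.

The criterion is stable under products and inverses of series with constant term $1$, because $\lfloor\nu/p^m\rfloor!\,\lfloor\nu'/p^m\rfloor!$ divides $\lfloor(\nu+\nu')/p^m\rfloor!$.

(2) Write $s_z=(1+u)\varepsilon$. Up to degree $N$ we have $(1+u)^{p^n}=\sum_{j\le N}\binom{p^n}{j}u^j$. By (1), the relevant coefficients of $u^j$ are bounded independently of $z$. The binomial coefficients with $j\geq1$ tend to $0$. For the last assertion take $N=p^m$, since $\mathcal B_m$ is generated in order $\le p^m$.

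(3) The quotient $\lfloor\nu/p^m\rfloor!/\lfloor\nu/p^{m+1}\rfloor!$ is divisible by $p$ as soon as some $\nu_i\ge p^{m+1}$. The image of $\mathcal B_m$ in $\mathcal B_{m+1}/p$ therefore has bounded order, and so is finite over $\mathcal O_A$.

Let $U\subset A$ be an affine open and let $b_1,\dots,b_l$ generate $\mathcal B_m(U)$. There are monic polynomials $f_i$ over $\mathcal O(U)$ with $f_i(b_i)\in p\,\mathcal B_{m+1}(U)$. Over the tube of $U_k$, the open conditions $|f_i(b_i)|<1$ hold on $W_{m+1}$ and imply $|b_i|\le1$. Finitely many such tubes form a closed cover of $A_K^{\mathrm{an}}$, and (3) follows. ∎

### 2.3. Overconvergent sheaves

Theorem 3.1 (1) will show that $\Sigma=\bigcap W_m$. By compactness and Proposition 2.2 (3), the $W_m$ then form a fundamental system of neighbourhoods of $\Sigma$. Hence
$$\mathcal B^\dagger=\varinjlim_m\widehat{\mathcal B}_m[1/p].$$
Over an affine open, the terms are the algebras of nested affinoid domains in a smooth space. They are regular, and the transition maps are flat.

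It follows that $\mathcal B^\dagger$ is coherent and flat over each $\widehat{\mathcal B}_m$. Its category of coherent modules is the colimit of the categories of coherent sheaves on the $W_m$. Every coherent $\mathcal B^\dagger$-module is thus perfect, and comes from a coherent $\widehat{\mathcal B}_m$-module for some $m$.

## 3. Convergent connections and the universal cover

### 3.1. Statement

For $x=(x_n)\in\tilde A(C)$ choose lifts $z_n\in A^\natural(\mathcal O_C)$ of the $x_n$. Then $pz_{n+1}-z_n\in\omega\otimes\mathcal O_C$, so the limit
$$\sigma(x)=\lim_{n\to\infty}p^nz_n$$
exists in the fiber over $x_0$ and does not depend on the lifts. The map $\sigma$ is a homomorphism.

An element $x\in\mathrm T_pA$ defines, by the Weil pairing, a homomorphism $e_x:X[p^\infty]\to\mu_{p^\infty}$ over $\mathcal O_C$. The Hodge–Tate map is $\theta(x)=\operatorname{dlog}e_x\in\omega\otimes\mathcal O_C$. We use the fact that *$\sigma$ agrees with $\theta$ on $\mathrm T_pA$, up to a global sign* ([MM74, I.2.6.2]; [Mac20, §§3.4 and 5.2]).

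**Theorem 3.1.**

1. *A point $z$ is convergent if and only if all the $c_\nu(z)$ are integral. Hence $\Sigma=\bigcap_mW_m$.*
2. *The homomorphism $\sigma$ has image $\Sigma(C)$ and kernel $\mathrm T_pA^{\mathrm{mult}}$.*

### 3.2. Proof of Theorem 3.1

(1) Let $\Delta\subset X_C^{\mathrm{an}}$ be the tube of the origin, an open unit polydisc with coordinates $t$. The map $(x,t)\mapsto(x,x+t)$ identifies $X_C^{\mathrm{an}}\times\Delta$ with the tube of the diagonal.

The isomorphism $\mu^*L_z\cong L_z\boxtimes L_z$ is horizontal. Indeed, the two connections differ by a global $1$-form that vanishes on both axes. The Taylor isomorphism $\mathrm{pr}_1^*L_z\to\mu^*L_z$ is therefore multiplication by $s_z(t)$.

Thus $z$ is convergent exactly when $\sum c_\nu t^\nu$ is an invertible analytic function on $\Delta$. As $c_0=1$, this means that $|c_\nu|\le1$ for all $\nu$. The last assertion follows from Proposition 2.2 (1).

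(2) The $c_\nu$ are polynomial functions on each fiber of $A^\natural\to A$. By Proposition 2.2 (2), all the $c_\nu(\sigma(x))$ are integral, so $\sigma(x)\in\Sigma(C)$. Since $\tilde A(C)\to A(C)$ is onto, it remains to study the fiber over $0$.

Let $\eta\in\omega\otimes C$ and let $z$ be the connection $d+\eta$. Then $s_z=\exp(-\int\eta)$ is a homomorphism of formal groups $\widehat X\to\widehat{\mathbb G}_m$ over $C$. By (1), $z$ is convergent if and only if this homomorphism is defined over $\mathcal O_C$. So $-\operatorname{dlog}$ identifies $\operatorname{Hom}_{\mathcal O_C}(X[p^\infty]^0,\mu_{p^\infty})$ with the fiber of $\Sigma(C)$ over $0$.

Apply Cartier duality to the connected–étale sequence of $X[p^\infty]$ and take Tate modules. We find that $x\mapsto e_x|_{X[p^\infty]^0}$ maps $\mathrm T_pA$ onto this group of homomorphisms, with kernel $\mathrm T_pA^{\mathrm{mult}}$. Since $\sigma=\pm\theta$ on $\mathrm T_pA$, the proof is complete. ∎

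**Remark 3.2.** A point of $A(\bar K)$ of order $N$ prime to $p$ is defined over an unramified extension $R'$ of $R$. Its unique torsion lift lies in $A^\natural(R')$, because $\omega\otimes R'$ is uniquely $N$-divisible. Thus $T\subset W_0$. As $T=pT$, Proposition 2.2 (2) gives $T\subset\Sigma$.

## 4. The Fourier–Mukai transform

### 4.1. Statements

The sheaf $\mathcal K_m=\mathcal P\otimes\mathcal D^{(m)}_{X\times A/A}$ is a left $\mathcal B_m$-module and a right $\mathcal D_X^{(m)}$-module. Here and below, inverse images of sheaves of rings are omitted from the notation. Let $\widehat{\mathcal K}_m$ be its completion and put $\mathcal K^\dagger=\varinjlim\widehat{\mathcal K}_m[1/p]$. On bounded above complexes define
$$\mathrm F_m(M)=Rp_{A*}\big(\widehat{\mathcal K}_m\otimes^L_{\widehat{\mathcal D}{}^{(m)}}p_X^{-1}M\big),\qquad \mathrm F(M)=Rp_{A*}\big(\mathcal K^\dagger\otimes^L_{\mathcal D^\dagger}p_X^{-1}M\big).$$
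These are complexes of $\widehat{\mathcal B}_m$-modules and of $\mathcal B^\dagger$-modules respectively.

For a perfect complex $E$ on $X$, we write $\operatorname{Ind}E$ for $\widehat{\mathcal D}{}^{(m)}\otimes^LE$ or $\mathcal D^\dagger\otimes^LE$, according to the context. We use the same notation on $A$, with $\widehat{\mathcal B}_m$ or $\mathcal B^\dagger$.

**Theorem 4.1.**

1. *The functors $\mathrm F_m:\operatorname{Perf}(\widehat{\mathcal D}{}^{(m)})\to\operatorname{Perf}(\widehat{\mathcal B}_m)$ and $\mathrm F:D^b_{\mathrm{coh}}(\mathcal D^\dagger)\to D^b_{\mathrm{coh}}(\mathcal B^\dagger)$ are equivalences.*
2. *Both send $\operatorname{Ind}E$ to $\operatorname{Ind}\Phi(E)$.*
3. *For $M$ perfect over $\widehat{\mathcal D}{}^{(m)}$, one has $\mathcal B^\dagger\otimes\mathrm F_m(M)\cong\mathrm F(\mathcal D^\dagger\otimes M)$.*
4. *For $K'/K$ finite, $z\in\Sigma(K')$ and $M\in D^b_{\mathrm{coh}}(\mathcal D^\dagger)$, one has*
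$$K'\otimes^L_{z,\mathcal B^\dagger}\mathrm F(M)\cong R\Gamma(X_k,\Omega_X^\bullet\otimes L_z\otimes M)[g].$$

### 4.2. Generators

In this subsection $(Y,\mathcal R_m,\mathcal R^\dagger)$ stands for either $(X,\mathcal D^{(m)},\mathcal D^\dagger)$ or $(A,\mathcal B_m,\mathcal B^\dagger)$. Put $M(r)=\mathcal O(r)\otimes M$, so that $R\mathrm{Hom}(\operatorname{Ind}\mathcal O(-r),M)=R\Gamma(M(r))$.

**Lemma 4.2.** *Let $M$ be a coherent $\widehat{\mathcal R}_m$-module. For $r$ large, $M(r)$ has no higher cohomology and $M$ is a quotient of a finite sum of copies of $\operatorname{Ind}\mathcal O(-r)$.*

*Proof.* Suppose first that $\varpi M=0$. Then $M$ is generated by a coherent $\mathcal O$-submodule $M_0$, which gives the second assertion.

Filter $M$ by the images of $M_0$ under the operators of order $\le j$. By Proposition 2.1 (2), $\operatorname{gr}M$ is a coherent sheaf on $Y_k\times\operatorname{Spec}(S_m/\varpi)$. This scheme is projective over a Noetherian ring. By Serre's theorem, $(\operatorname{gr}M)(r)$ has no higher cohomology for $r$ large. The same then holds for each step of the filtration, and for their union $M(r)$.

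In general, the modules $\varpi^nM/\varpi^{n+1}M$ are successive quotients of $M/\varpi M$. By Noetherianity, only finitely many occur up to isomorphism. Choose $r$ large enough for all of them.

Then $(M/\varpi^n)(r)$ has no higher cohomology, and the transition maps on global sections are onto. Passing to the limit gives the vanishing. Generators of $M/\varpi$ lift to $M$, and the lifts generate by Nakayama's lemma. ∎

**Lemma 4.3.** *Let $N$ be a coherent $\mathcal B^\dagger$-module. For $r$ large, $N(r)$ is generated by global sections and has no higher cohomology.*

*Proof.* Generation follows from Lemma 4.2 and §2.3.

For $r\geq 1$, the sheaf $\mathcal O(r)$ has no higher cohomology on $A\otimes R/\varpi^n$. By Proposition 2.1 (2), the same holds for $(\mathcal B_m/\varpi^n)(r)$. It then holds for $\widehat{\mathcal B}_m(r)$, the transition maps on sections being onto, and hence for $\mathcal B^\dagger(r)$.

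Choose an exact sequence $N_g\to\cdots\to N_0\to N\to0$ in which $N_j$ is a finite sum of copies of $\mathcal B^\dagger(-r_j)$. The space $A_k$ has cohomological dimension at most $g$, so any $r>\max r_j$ gives the vanishing. ∎

**Lemma 4.4.** *The objects $\operatorname{Ind}E$, with $E$ perfect on $Y$, generate $\operatorname{Perf}(\widehat{\mathcal R}_m)$ and $D^b_{\mathrm{coh}}(\mathcal R^\dagger)$ under shifts, cones and direct summands.*

*Proof.* Let $M\in D^b_{\mathrm{coh}}(\widehat{\mathcal R}_m)$ have top cohomology in degree $i$. By Lemma 4.2, there is a map from a finite sum of copies of $\operatorname{Ind}\mathcal O(-r)[-i]$ to $M$ which is onto on $\mathcal H^i$. Repeat this with the cone. For any $n$ we obtain a triangle $Q\to M\to M'$, where $Q$ is built from induced objects and $M'\in D^{\le-n}$.

If $M$ is perfect and $n$ is large, then $\operatorname{Hom}(M,M')=0$, because $Y_k$ has finite cohomological dimension. So $M$ is a direct summand of $Q$.

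A coherent $\mathcal R^\dagger$-module is perfect and of the form $\mathcal R^\dagger\otimes M$ with $M$ coherent. The same argument applies after tensoring the triangle with $\mathcal R^\dagger$. Finally, coherent modules generate $D^b_{\mathrm{coh}}(\mathcal R^\dagger)$. ∎

### 4.3. Proof of Theorem 4.1

*Proof of (2).* By Proposition 2.1 (1), we have $\mathcal K_m=\mathcal E_m\otimes\mathcal P=\mathcal B_m\otimes_{\mathcal O_A}\mathcal P$ as a $(\mathcal B_m,\mathcal O_{X\times A})$-bimodule. The projection formula gives
$$Rp_{A*}\big((\mathcal K_m/\varpi^n)\otimes^Lp_X^*E\big)\cong(\mathcal B_m/\varpi^n)\otimes^L\Phi(E).$$
The complexes $E$ and $\Phi(E)$ are perfect, so the derived limit over $n$ is an isomorphism $\mathrm F_m(\operatorname{Ind}E)\cong\operatorname{Ind}\Phi(E)$. Direct images commute with filtered colimits on Noetherian spaces, which gives the assertion for $\mathrm F$.

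*Proof of (1).* The inclusion $\mathcal P\subset\mathcal K_m$ induces an $\mathcal O_A$-linear natural transformation $\alpha_M:\Phi(M)\to\mathrm F_m(M)$. Here $\Phi$ is applied to the underlying complex of $\mathcal O_X$-modules. The isomorphism just constructed is the $\widehat{\mathcal B}_m$-linear extension of
$$\Phi(E)\longrightarrow\Phi(\operatorname{Ind}E)\xrightarrow{\ \alpha\ }\mathrm F_m(\operatorname{Ind}E).$$
By adjunction and naturality, the map
$$\beta_M:R\mathrm{Hom}(\operatorname{Ind}E,M)\longrightarrow R\mathrm{Hom}(\mathrm F_m\operatorname{Ind}E,\mathrm F_mM)$$
is therefore the composite
$$R\mathrm{Hom}_{\mathcal O}(E,M)\xrightarrow{\ \Phi\ }R\mathrm{Hom}_{\mathcal O}(\Phi E,\Phi M)\xrightarrow{\ \alpha_M\ }R\mathrm{Hom}_{\mathcal O}(\Phi E,\mathrm F_mM).$$

Take $M=\operatorname{Ind}E'$, and let $\bar M=(\mathcal D^{(m)}/\varpi)\otimes^LE'$ be the cone of $\varpi$ on $M$. This is a bounded quasi-coherent complex. For $\bar M$, the first arrow is an isomorphism by Mukai's theorem. So is the second, because $\mathcal K_m/\varpi=\mathcal P\otimes p_X^*(\mathcal D^{(m)}/\varpi)$.

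The source and target of $\beta_M$ are
$$R\Gamma(E^\vee\otimes^L\widehat{\mathcal D}{}^{(m)}\otimes^L E')\quad\text{and}\quad R\Gamma\big((\Phi E)^\vee\otimes^L\widehat{\mathcal B}_m\otimes^L\Phi E'\big).$$
Both are derived $\varpi$-complete, and $\beta_M$ is an isomorphism modulo $\varpi$. Hence $\beta_M$ is an isomorphism. Inverting $p$ and taking the colimit over $m$ gives the same conclusion for $\mathrm F$.

By Lemma 4.4 on $X$, both functors are fully faithful and take values in the stated categories. Their sources are idempotent complete, so their essential images are stable under direct summands. These images contain all induced objects, by (2) and Mukai's theorem. Lemma 4.4 on $A$ finishes the proof.

*Proof of (3).* The map $\widehat{\mathcal K}_m\to\mathcal K^\dagger$ induces a natural morphism between the two sides. It is an isomorphism on induced objects by (2), hence on all perfect complexes by Lemma 4.4.

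*Proof of (4).* Let $R'$ be the ring of integers of $K'$. As $z\in W_0$, we may write $z=(y,\nabla)\in A^\natural(R')$. A basis of $\operatorname{Lie}X$ gives commuting operators $\nabla_1,\dots,\nabla_g$ on $\mathcal P_y$. We have
$$R'\otimes_{y,\mathcal O_A}\mathcal B_0=R'[\nabla_1,\dots,\nabla_g],$$
and $z$ is the origin of this affine space.

The ring $\mathcal B^\dagger$ is flat over $\mathcal B_0$, and $R'\otimes_{z,\mathcal B_0}\mathcal B^\dagger=K'$ because $z$ lies in every $W_m$. Hence $K'\otimes^L_{\mathcal B^\dagger}\mathcal K^\dagger$ is the Koszul complex of the $\nabla_i$, in degrees $[-g,0]$, on
$$R'\otimes^L_{y,\mathcal O_A}\mathcal K^\dagger=\mathcal P_y\otimes_{\mathcal O_X}\mathcal D^\dagger .$$
This last equality holds because $\mathcal K_m$ is flat over $\mathcal O_A$ and $R'$ is a perfect $\mathcal O_A$-module, so that the tensor product commutes with completion.

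The $\mathcal B^\dagger$-module $K'$ is perfect, so the projection formula applies. It identifies $K'\otimes^L\mathrm F(M)$ with the derived global sections of the Koszul complex of the $\nabla_i$ acting on $\mathcal P_y\otimes M$. Since $\Omega^1_X=\mathcal O_X\otimes\omega$, that Koszul complex is the de Rham complex of $L_z\otimes M$ shifted by $g$. ∎

## 5. Torsion points on analytic subsets

### 5.1. Statement

In this section $k$ is finite with $q$ elements, and $C$ is the completion of $\bar K$.

**Theorem 5.1.** *Let $Z\subset W_m$ be a closed $K$-analytic subset. Then $T\cap Z$ is a finite union of cosets $t+T_B$, where each $B\subset A_{\bar k}$ is an abelian subvariety with $2\dim B\le\dim Z$.*

The subvarieties $B$ are not required to lift to $A$. After enlarging $K$, we may assume that all endomorphisms of $A_{\bar k}$ are defined over $k$. From now on we work with rigid spaces over $C$, and identify reduced subspaces with their sets of $C$-points.

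### 5.2. Reminder on the crystalline action

By Drinfeld's rigidity lemma [Kat81, Lemma 1.1.3], $\operatorname{End}(A\otimes R/p^2)$ is a subring of $\operatorname{End}(A_k)$ containing $p^c\operatorname{End}(A_k)$ for some $c\geq0$.

The ideal $(p^2)$ of $R/p^n$ has nilpotent divided powers. By the crystalline nature of the universal extension [MM74, Chapter II, §1], this subring acts on the $p$-adic completion of $A^\natural$, and hence on $W_0$. Write $u^\natural$ for the action of $u$. It lifts $u$, so it agrees with $u$ on $T$.

Differentiating gives a representation $\rho$ of $\operatorname{End}(A_k)\otimes\mathbb Q$ on $\operatorname{Lie}A^\natural_K$. It is the natural representation on $H^1_{\mathrm{cris}}(X_k)\otimes K$. In particular $\rho(u)$ and $u$ have the same characteristic polynomial [KM74].

Let $\pi\in\operatorname{End}(A_k)$ be the Frobenius endomorphism. The eigenvalues of $\rho(\pi)$ are algebraic numbers all of whose complex absolute values equal $q^{1/2}$. Any Frobenius element $\gamma\in\operatorname{Gal}(\bar K/K)$ acts on $T$ as $\pi$.

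### 5.3. Groups containing the torsion

**Lemma 5.2.** *Let $G$ be a quasi-compact separated rigid group over $C$, and let $f:G\to W_0$ be a homomorphism whose image contains $T$. Then $df$ is surjective.*

*Proof.* Choose a flat formal model $\mathfrak G$ of $G$ mapping to the completion of $A$. The map of special fibers is dominant, because $T$ is dense in $A_{\bar k}$. By generic flatness and the fiberwise criterion, $\mathfrak G$ is faithfully flat over some non-empty open subset. Translating by $T$ shows that $G\to A_C^{\mathrm{an}}$ is flat and surjective.

Rigid groups in characteristic $0$ are smooth. So the kernel $G_0$ of this map is smooth, and therefore so is the map. Thus $\operatorname{im}(df)+\omega_C=\operatorname{Lie}A^\natural_C$.

Suppose that $df$ is not surjective. Then some non-zero $v\in\operatorname{Lie}X_C=\omega_C^\vee$ vanishes on $\operatorname{im}(df)\cap\omega_C$. The homomorphism $v\circ f:G_0\to\mathbb G_a$ has zero differential. Its image is finite because $G_0$ is quasi-compact, so it is zero.

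Cover $A^{\mathrm{an}}_C$ by finitely many affinoids $U$, and lift $v$ to sections $b_U$ of the bundle $\mathfrak a$ of (2.1). As a function on $A^\natural$, each lift satisfies $b_U(z+\eta)=b_U(z)-v(\eta)$ for $\eta\in\omega_C$. Hence $b_U\circ f$ is invariant under $G_0$.

The space $G\times_AG=G\times G_0$ is reduced. By faithfully flat descent [BG98], $b_U\circ f$ comes from a function $h_U$ on $U$. The sections $b_U-h_U$ glue to a global lift of $v$. By GAGA, this contradicts the injectivity of the boundary map of (2.1). ∎

### 5.4. Proof of Theorem 5.1

For $n$ large, multiplication by $p^n$ is an étale map $W_0\to W_m$ which is bijective on $T$ and on each $T_B$. Replacing $Z$ by its preimage, we may assume that $m=0$.

Put $S=T\cap Z$. Since $Z$ is defined over $K$, we have $\pi S=S$. Let $V$ be an irreducible component of the Zariski closure of $S$ in $A_{\bar k}$. It suffices to find $s\in T$ and an abelian subvariety $B$ such that
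$$s+T_B\subset S,\qquad V\subset s+B,\qquad 2\dim B\le\dim Z .$$

*Step 1: a minimal analytic closure.* Call a subset $S'\subset S\cap V$ *large* if it is dense in $V$ and $\pi^aS'=S'$ for some $a\geq1$. The set $S\cap V$ is large. For $n\ge0$, let $Y(S',n)$ be the smallest closed analytic subset of $W_0$ containing $p^{-n}S'\subset T$.

This subset has finitely many irreducible components, and a power of $\gamma$ fixes each of them. Hence, for at least one component $Y_1$, the set $\{s\in S':p^{-n}s\in Y_1\}$ is large.

Choose a large $S'$ and an integer $n$ for which $Y=Y(S',n)$ has the least possible dimension. By the preceding remark, we may shrink $S'$ so that $Y$ is irreducible.

Apply the remark again, to $(S',n+c)$. We get an irreducible component $Y'$ of $Y(S',n+c)$ and a large $S''\subset S'$ with $p^{-n-c}S''\subset Y'$. Minimality gives $\dim Y'\ge\dim Y$ and $Y(S'',n)=Y$. In particular, there is $s\in S''$ such that $t=p^{-n}s$ is a smooth point of $Y$.

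*Step 2: $Y$ is a coset.* Choose $a\geq1$ with $\pi^aS'=S'$ and $\pi^as=s$. The endomorphisms $p^c$ and $(p^c\pi^a)^\natural$ of $W_0$ are étale. Both send $p^{-n-c}S'$ to $p^{-n}S'$, so both map $Y'$ into $Y$. Both send $t'=p^{-c}t$ to $t$.

Since $\dim Y'\geq\dim Y$, each of them maps the germ $(Y',t')$ onto the smooth germ $(Y,t)$. In logarithmic coordinates centred at $t'$ and $t$, they are the linear maps $p^c$ and $p^c\rho(\pi)^a$. Consequently the germ $\log(Y-t)$ at the origin of $\operatorname{Lie}A_C^\natural$ is stable under $\rho(\pi)^a$.

Let $I$ be the ideal of this germ in the formal power series ring, and let $\mathfrak m$ be the maximal ideal. On forms of degree $d$, the eigenvalues of $\rho(\pi)^a$ have complex absolute value $q^{ad/2}$. Different degrees therefore share no eigenvalue. It follows that each $I+\mathfrak m^N$ is homogeneous, and hence so is $I$. A smooth germ with homogeneous ideal is linear. So $Y$ agrees near $t$ with $t+\exp\mathfrak h$, for a subspace $\mathfrak h$ of dimension $\dim Y$.

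The stabilizer $H$ of $Y$ in $W_0$ is a closed analytic subgroup. Since $Y$ is irreducible, $H$ contains $\exp v$ for all small $v\in\mathfrak h$. Thus $\dim H\geq\dim Y$, and $Y=t+H$.

*Step 3: the torsion of $H$.* Let $B$ be the image of $H$ in $A(\bar k)$. It is the image of the special fiber of a flat formal model of the connected space $H$. So it is a connected constructible subgroup, that is, an abelian subvariety.

We claim that $T\cap H=T_B$. One inclusion is clear. Conversely, let $b\in T_B$, and choose $h\in H$ with the same image in $A(\bar k)$. Then $h-b$ lies in an extension of the formal group of $A$ by $\omega\otimes\mathcal O_C$, so $p^N(h-b)\to0$. Let $N\to\infty$ through integers with $p^Nb=b$. Then $p^Nh\to b$, and so $b\in H$.

Hence $p^{-n}S'\subset T\cap Y=t+T_B$. By the definition of $Y$, we also have $p^nY\subset Z$. It follows that
$$S'\subset s+T_B\subset S,\qquad V\subset s+B,\qquad \dim H\le\dim Z .$$

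*Step 4: the dimension of $B$.* By Poincaré reducibility, there is $u\in p^c\operatorname{End}(A_k)$ which is a multiple of an idempotent and whose image is complementary to $B$. Then $T_B+u(T)=T$, and $\rho(u)$ has rank $2(g-\dim B)$. Apply Lemma 5.2 to
$$H\times W_0\longrightarrow W_0,\qquad(h,w)\longmapsto h+u^\natural(w).$$
It gives $2g\le\dim H+2(g-\dim B)$. Therefore $2\dim B\le\dim H\le\dim Z$. ∎

## References

* [B+22] C. Blakestad, D. Gvirtz, B. Heuer, D. Shchedrina, K. Shimizu, P. Wear, Z. Yao, *Perfectoid covers of abelian varieties*, Math. Res. Lett. 29 (2022).
* [Ber96] P. Berthelot, *$\mathcal D$-modules arithmétiques I. Opérateurs différentiels de niveau fini*, Ann. Sci. École Norm. Sup. 29 (1996).
* [Ber00] P. Berthelot, *$\mathcal D$-modules arithmétiques II. Descente par Frobenius*, Mém. Soc. Math. France 81 (2000).
* [BG98] S. Bosch, U. Görtz, *Coherent modules and their descent on relative rigid spaces*, J. reine angew. Math. 495 (1998).
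* [BSS18] B. Bhatt, C. Schnell, P. Scholze, *Vanishing theorems for perverse sheaves on abelian varieties, revisited*, Selecta Math. 24 (2018).
* [Car11] D. Caro, *Holonomie sans structure de Frobenius et critères d'holonomie*, Ann. Inst. Fourier 61 (2011).
* [Col84] R. Coleman, *Hodge–Tate periods and $p$-adic abelian integrals*, Invent. Math. 78 (1984).
* [EK21] H. Esnault, M. Kerz, *Étale cohomology of rank one $\ell$-adic local systems in positive characteristic*, Selecta Math. 27 (2021).
* [Hac04] C. Hacon, *A derived category approach to generic vanishing*, J. reine angew. Math. 575 (2004).
* [Hin88] M. Hindry, *Autour d'une conjecture de Serge Lang*, Invent. Math. 94 (1988).
* [HK15] C. Hacon, S. Kovács, *Generic vanishing fails for singular varieties and in characteristic $p>0$*, in Recent advances in algebraic geometry, Cambridge Univ. Press, 2015.
* [Huy97] C. Huyghe, *$\mathcal D^\dagger$-affinité de l'espace projectif*, Compositio Math. 108 (1997).
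* [Huy04] C. Noot-Huyghe, *Transformation de Fourier des $\mathcal D$-modules arithmétiques I*, in Geometric aspects of Dwork theory, de Gruyter, 2004.
* [Kat81] N. Katz, *Serre–Tate local moduli*, in Surfaces algébriques, Lecture Notes in Math. 868, 1981.
* [KM74] N. Katz, W. Messing, *Some consequences of the Riemann hypothesis for varieties over finite fields*, Invent. Math. 23 (1974).
* [KW15] T. Krämer, R. Weissauer, *Vanishing theorems for constructible sheaves on abelian varieties*, J. Algebraic Geom. 24 (2015).
* [Lau96] G. Laumon, *Transformation de Fourier généralisée*, arXiv:alg-geom/9603004.
* [Mac20] M. Maculan, *Rigid analytic Stein algebraic groups are affine*, arXiv preprint, 2020.
* [MM74] B. Mazur, W. Messing, *Universal extensions and one dimensional crystalline cohomology*, Lecture Notes in Math. 370, 1974.
* [Muk87] S. Mukai, *Fourier functor and its application to the moduli of bundles on an abelian variety*, Adv. Stud. Pure Math. 10 (1987).
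* [PR01] A. Polishchuk, M. Rothstein, *Fourier transform for $D$-algebras, I*, Duke Math. J. 109 (2001).
* [Qin26] J. Qin, *The arithmetic de Rham stack*, arXiv:2608.20203.
* [Ray83] M. Raynaud, *Sous-variétés d'une variété abélienne et points de torsion*, in Arithmetic and geometry I, Birkhäuser, 1983.
* [Rot96] M. Rothstein, *Sheaves with connection on abelian varieties*, Duke Math. J. 84 (1996).
* [Sch15] C. Schnell, *Holonomic $\mathcal D$-modules on abelian varieties*, Publ. Math. IHÉS 121 (2015).
* [Vig22] F. Viguier, *Fourier–Mukai transform for $\mathcal D^{(0)}$-modules over formal abelian schemes*, arXiv:2207.01857.
* [Vir00] A. Virrion, *Dualité locale et holonomie pour les $\mathcal D$-modules arithmétiques*, Bull. Soc. Math. France 128 (2000).
* [Wei16] R. Weissauer, *Vanishing theorems for constructible sheaves on abelian varieties over finite fields*, Math. Ann. 365 (2016).
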